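# The multiplication table problem in every dimension, with arbitrary side lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$ we determine, up to a constant factor and uniformly in the side lengths, the number of distinct products $n_1\cdots n_{k+1}$ with $n_i\le N_i$. This was known for $k\le5$, and for larger $k$ only in a restricted range. The powers of the logarithms are given by a convex program. The powers of the iterated logarithms involve the persistence exponent of a Brownian motion above a random wall. The same formula holds for polynomials over finite fields and for permutations.

## 1. Introduction

Put
$$A_{k+1}(N_1,\dots,N_{k+1})=\#\{n_1\cdots n_{k+1}:n_i\le N_i\}.$$
Let $H^{(k+1)}(x,\mathbf y,2\mathbf y)$ count the integers $n\le x$ divisible by some product $d_1\cdots d_k$ with $y_i<d_i\le2y_i$.

### Previous results

Ford [F] found the order of magnitude of both quantities for $k=1$, which is Erdős's multiplication table problem. Koukoulopoulos treated equal sides for all $k$ in [K1], and arbitrary sides for $k\le5$ in [K2].

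For $k\ge6$, [K2, Theorem 1.5] gives an upper bound, which is sharp under a condition on the sides (condition (1.1) there). Koukoulopoulos explains why his formula can fail without that condition, and leaves the general case open. To my knowledge, even the correct powers of the logarithms were unknown.

The case $k=1$ is due to Meisner [M] for polynomials, and to Eberhard, Ford and Green [EFG] for permutations. Eberhard, Ford and Koukoulopoulos [EFK] treated permutations with $k$ fixed sets of comparable sizes. Recent work concerns other regimes: asymptotics for $k=1$ [GS], and $k$ large in terms of the sides [ST].

### The formula

Given $1=b_0\le b_1\le\dots\le b_k$, put
$$\ell_i=3+\lfloor\log(b_i/b_{i-1})\rfloor,\qquad T_j=\ell_1+\dots+\ell_j,\qquad T_0=0.$$
For $1\ge a_1\ge\dots\ge a_k\ge\frac12$, define $\lambda_{k+1}=1$ and
$$z_j=\lambda_{j+1}^{1/a_j},\quad m_j=1+z_j,\quad \lambda_j=m_j^{a_j},\qquad 
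\Phi(\mathbf a)=\sum_{i=1}^k\ell_i(\lambda_i-1)-\sum_{j=1}^ka_jT_j .$$
The function $\Phi$ is convex, because $a\log(1+e^{x/a})$ is jointly convex and increasing in $x$. **From now on $\mathbf a$ is a minimiser and $\Phi$ is the minimum.**

Put $a_{k+1}=0$. For $1\le v\le k$, choose $i=i(v)\le v$ with $\ell_i$ maximal, and set
$$\mu_v=a_v-a_{v+1},\qquad D_v=\sum_{j\le v}\frac{\partial\Phi}{\partial a_j},\qquad w_v=\frac{\sqrt{T_v}}{1+\mu_v\sqrt{T_v}},$$
$$\beta_v=\min\Big\{1,\frac{(1+T_v-T_i)(w_v+T_{i-1}+D_v)}{T_v}\Big\}.$$

Let $W,B$ be independent standard Brownian motions. In Section 6 we show that there is an exponent $\gamma(a,\vartheta)\in[a,1]$, with $\gamma(a,0)=1$, such that
$$\mathbb E\Big[\mathbb P\big(W_t+\vartheta B_t\ge-1\text{ for all }t\le r^2\mid W\big)^a\Big]\asymp r^{-\gamma(a,\vartheta)}\qquad(r\ge1).\tag{1.1}$$
With $z=z_v$ and $m=z+v-i(v)+1$, put
$$\gamma_v=\gamma\Big(a_v,\ \frac{\sqrt{z(m-z)}\,\log z}{m\log m-z\log z}\Big).$$
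Finally, define
$$\boxed{\ \Theta(b_1,\dots,b_k)=\frac{e^{\Phi}}{\sqrt{T_k}}\ \prod_{v<k}\big(1+\mu_v\sqrt{T_v}\big)^{-a_v}\prod_{v\le k}\beta_v^{\gamma_v}.\ }$$

**Theorem 1.** *Fix $k\ge1$. The following hold with implied constants depending only on $k$.*

**(a)** *If $3\le N_1\le\dots\le N_{k+1}$, then*
$$A_{k+1}(N_1,\dots,N_{k+1})\asymp N_1\cdots N_{k+1}\,\Theta(\log N_1,\dots,\log N_k).$$
*If $3\le y_1\le\dots\le y_k$ and $2^ky_1\cdots y_k\le x/y_k$, then*
$$H^{(k+1)}(x,\mathbf y,2\mathbf y)\asymp x\,\Theta(\log y_1,\dots,\log y_k).$$

**(b)** *Let $1\le b_1\le\dots\le b_{k+1}$ be integers with sum $n$. Uniformly in $q$, the number of distinct products $G_1\cdots G_{k+1}$ of monic $G_j\in\mathbb F_q[t]$ with $\deg G_j=b_j$ is $\asymp q^n\Theta(b_1,\dots,b_k)$.*

**(c)** *For the same $b_j$, the proportion of permutations in $S_n$ with disjoint fixed sets of sizes $b_1,\dots,b_{k+1}$ is $\asymp\Theta(b_1,\dots,b_k)$.*

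In particular, the density of the table is always $e^\Phi$ up to a bounded power of $T_k$. When all the $a_j$ are equal, $e^\Phi T_k^{-1/2}\beta_k$ has the order of Koukoulopoulos's expression.

New behaviour starts at $k=6$. If $M$ and $\log\log N/\log\log M$ are large, then
$$\frac{A_7(M,M,M,M,M,N,N)}{M^5N^2}\asymp e^{\Phi}\,\frac{(\log\log M)^{1-a_1/2-\gamma_5}}{(\log\log N)^{3/2}}.\tag{1.2}$$
I do not have a closed form for $\gamma(a,\vartheta)$. It is defined by (1.1).

### Method

Once primes are grouped into cells of equal reciprocal sum, Ford's measure $L$ of the spread of divisors no longer depends on the arithmetic setting. As in [M], an estimate uniform in $q$ then also covers permutations. We therefore solve one Poisson model.

Earlier lower bounds weight all factorisations equally. We use a non-uniform distribution on factorisations, read off from the minimiser $\mathbf a$.

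Several ingredients come from elsewhere. The extra obstructions for $k\ge6$ were identified in [K2, §2.2]. Entropy along flags is inspired by [FGK]. Moving barriers are a standard device for branching random walks. The almost sure analogue of (1.1) is due to Mallein and Miłoś [MM].

Throughout, $c,C>0$ depend only on $k$ and may change from line to line.

## 2. Reduction to a Poisson model

The integers $t\in[1,T_k]$ are *cells*, and $(T_{i-1},T_i]$ is *block* $i$. Cell $t$ contains $X_t$ points, where the $X_t$ are independent Poisson variables of mean $1$. We write $X(J)=\sum_{t\in J}X_t$.

Each point of cell $t$ has an independent *size* in $[0,Ce^t]$. Its law depends only on $t$ and gives mass $O(e^{-t})$ to every unit interval.

The colours *available* in block $i$ are $i,\dots,k+1$. A *colouring* $\chi$ gives each point an available colour. Let $\Sigma(\chi)\in\mathbb R^k$ list the total sizes of colours $1,\dots,k$. Put
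$$L=\operatorname{vol}\bigcup_\chi\big(\Sigma(\chi)+[0,1)^k\big),\qquad \mathcal M=Le^{-T_1-\dots-T_k}.$$
Clearly
$$\text{adding a point multiplies $L$ by a factor in }[1,k+1].\tag{2.1}$$

**Theorem 2.** $\mathbb E\mathcal M\asymp\Theta$.

Sections 3–8 prove this. Here we deduce Theorem 1.

Give a prime $p$ size $\log p$ and norm $p$. Give a monic irreducible $P$ size $\deg P$ and norm $q^{\deg P}$. In either setting, define $L(A)$ as above from the prime factors of $A$, allowing colour $j\le k$ only on primes of size at most $b_j$. Let
$$V=\sum_A L(A)/|A|,$$
summed over squarefree $A$ whose prime factors have size at most $b_k$.

**Lemma 3.** *Whenever $T_j=\log b_j+O(1)$ for all $j$, we have $V\asymp b_k\,\mathbb EL$ for a suitable instance of the model.*

*Proof.* In order of size, assign to the primes consecutive intervals of lengths $1/|P|$ in $(0,\infty)$. Label each point of a unit-rate Poisson process on $(0,T_k]$ by the prime whose interval contains it. Mertens' estimate, or the prime polynomial theorem, shows that this is an instance of the model, uniformly in $q$.

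Discard the primes whose intervals come within a large constant distance of some $T_j$. Their reciprocal sum is bounded, so by (2.1) both $V$ and $\mathbb EL$ change by bounded factors. For the remaining primes the two rules for available colours agree.

Each squarefree $A$ now occurs with probability $\asymp1/(b_k|A|)$. By (2.1), allowing repeated primes multiplies the expectation by at most $\prod_P(1+O(|P|^{-2}))\ll1$. ∎

Theorem 2 therefore gives
$$\frac{V}{b_k\prod_{j\le k}b_j}\asymp\Theta.\tag{2.2}$$

**Integers.** We use two results of Koukoulopoulos, both valid for all $k$.

* [K2, Theorem 1.7]: under the hypotheses in (a), $H^{(k+1)}(x,\mathbf y,2\mathbf y)/x$ is comparable to the left side of (2.2), with $b_j=\log y_j$. His cubes have side $\log2$, which changes only the constants.
* [K2, Theorem 1.1]: $A_{k+1}(N_1,\dots,N_{k+1})\asymp H^{(k+1)}(N_1\cdots N_{k+1},\mathbf y,2\mathbf y)$, where $y_j=N_j/2$.

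Replacing $N_j$ by $\max(N_j,6)$ changes $A_{k+1}$ by a bounded factor. Part (a) follows.

**Polynomials.** Let $\mathcal N$ be the count in (b). For each product fix one factorisation. Multiply together the identities $b_j=\sum_{Q_j\mid G_j}\Lambda(Q_j)$, where $\Lambda$ is the von Mangoldt function, and put $A=\prod_j(G_j/Q_j)$. Given $A$, there are at most $L(A)$ possible vectors $(\deg Q_j)_j$. Since $\sum_{\deg Q=d}\Lambda(Q)=q^d$,
$$\mathcal N\prod_{j\le k+1}b_j\le q^n\sum_{\deg A<n}\frac{L(A)}{|A|}\ll q^n\frac{n}{b_k}V.$$
In the last step, a prime power $P^e$ multiplies $L$ by at most $(e+1)^k$, so squarefull parts cost a bounded factor. As $n\asymp b_{k+1}$, the upper bound follows from (2.2).

For the lower bound, fix a small $\varepsilon=\varepsilon(k)$. Consider squarefree $A$ whose prime factors have degrees at most $b_{k+1}$ and outside $\bigcup_{j\le k+1}(\varepsilon b_j,b_j]$. With weights $L(A)/|A|$, their total weight is $\gg Vb_{k+1}/b_k$.

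By (2.1), those divisible by a given $P$ carry at most a proportion $(k+1)/|P|$ of the weight. So the prime factors of degree at most $b_j$ have mean total degree at most $(k+1)\varepsilon b_j$. By Markov's inequality, on at least half of the weight this total is less than $b_j/2$ for every $j\le k+1$.

For such an $A$, take any of its $L(A)$ degree vectors $(d_1,\dots,d_k)$ and put $d_{k+1}=\deg A-\sum_{j\le k}d_j$. Multiply $A$ by primes of degrees $b_j-d_j\in(b_j/2,b_j]$, for $j\le k+1$. There are $\gg q^n/(|A|\prod_{j\le k+1}b_j)$ choices. Each resulting polynomial is counted by $\mathcal N$ and arises at most $(k+1)!$ times. This proves (b).

**Permutations.** For fixed $n$, the factorisation type of a random monic polynomial of degree $n$ converges in law, as $q\to\infty$, to the cycle type of a random permutation. So (b) implies (c), exactly as in [M].

## 3. The minimiser

All $z_j,m_j,\lambda_j$ are $O(1)$. Also $z_k=1$, and $z_j\ge\sqrt2$ for $j<k$. With $m_{k+1}=1$, define a probability distribution on the colours available in block $i$ by
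$$p_{ij}=\frac1{m_j}\prod_{i\le l<j}\frac{z_l}{m_l}\asymp1 .$$
Write $p_{i,>j}=\sum_{l>j}p_{il}$ and
$$\mathsf H(x_1,\dots,x_n)=\sum_r x_r\log\frac{x_1+\dots+x_n}{x_r}.$$
For $n\ge2$ this is strictly increasing in each positive variable. For $i\le j\le k$, put
$$g_j(i)=\lambda_i\mathsf H(p_{ij},p_{i,>j})-1.$$
The chain rule and the identity $\lambda_{l+1}=\lambda_l(z_l/m_l)^{a_l}$ give
$$g_j(i)+1=\frac{\partial\lambda_i}{\partial a_j}
=m_j^{a_j-1}(m_j\log m_j-z_j\log z_j)\prod_{i\le l<j}\Big(\frac{z_l}{m_l}\Big)^{1-a_l}.\tag{3.1}$$
Regard $g_j$ as a step function on $(0,T_j]$, equal to $g_j(i)$ on block $i$. Put $G_j(s)=\int_s^{T_j}g_j$, with $G_j(s)=0$ for $s\ge T_j$. Then $D_v=\sum_{j\le v}G_j(0)$.

A *run* is a maximal interval of indices in $[1,k]$ on which $a_j$ is constant. If the run of $v$ starts at $u$, put
$$f_v(i)=\sum_{j=\max(u,i)}^vg_j(i),\qquad F_v(s)=\sum_{j=u}^vG_j(s)=\int_s^{T_v}f_v.$$
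For $u\le i\le v$, write $z=z_v$ and $m=m_i=z+v-i+1$. Then $p_{ii}=\dots=p_{iv}=1/m$, and
$$f_v(i)=m^{a_v-1}(m\log m-z\log z)-(m-z).\tag{3.2}$$

**Lemma 4.**

(a) *We have $\frac12<a_k\le a_1\le1-c$, $D_v\ge0$ and $\mu_vD_v=0$.*

(b) *We have $g_j(i+1)\ge g_j(i)+c$ for $i<j$, and $g_{j+1}(i)\le g_j(i)-c$ for $i\le j<k$.*

(c) *There is $\varepsilon_0=\varepsilon_0(k)>0$ such that, for $v<k$, the inequality $D_v\le\varepsilon_0T_v$ implies $\ell_{v+1}\gg T_v$.*

*Proof.* (a) Suppose $a_k=\frac12$. Since $\sqrt m\log m<m-1$ for $m>1$, (3.2) gives $f_k(i)<0$ for $i$ in the last run. By (3.1) this persists for earlier $i$. Raising the last run would therefore decrease $\Phi$, a contradiction.

Next, $m_j\log m_j-z_j\log z_j\ge2\log2>1$. If $a_1$ were close to $1$, (3.1) would give $g_j>0$ for every $j$ in the first run. Lowering that run would decrease $\Phi$.

It follows that we may raise $a_1,\dots,a_v$ together, and also lower them if $\mu_v>0$. This gives the assertions about $D_v$.

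(b) The first inequality follows from (3.1) and (a). For the second, note that
$$p_{i,j+1}/p_{ij}=\lambda_{j+1}^{1/a_j-1/a_{j+1}}\le1,\qquad p_{i,>j+1}\le p_{i,>j}-c.$$

(c) By (a) and (b),
$$-D_v\le G_{v+1}(0)\le G_v(0)-cT_v+C\ell_{v+1}\le D_v-cT_v+C\ell_{v+1}.\qquad∎$$

Call $v$ *tight* if $D_v\le\varepsilon_0T_v$. The last index of every run is tight. List the tight indices as $v_1<\dots<v_R=k$, and put $v_0=0$ and $J_r=(T_{v_{r-1}},T_{v_r}]$. If $v$ is not tight, then $\mu_v=0$ and $\beta_v\asymp1$.

**Lemma 5.** *For $0\le j\le v$, we have $F_v(T_j)\asymp\min(T_v-T_j,\ T_j+D_v)$.*

*Proof.* We have $F_v(0)=D_v$, $F_v(T_v)=0$ and $f_v=O(1)$, which gives the upper bound. For the lower bound it suffices to show that
$$i'<i\le v\quad\Longrightarrow\quad f_v(i)\ge c\ \text{ or }\ f_v(i')\le-c.\tag{3.3}$$
Indeed, then either $f_v\ge c$ everywhere above $T_j$, or $f_v\le-c$ everywhere below it.

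By Lemma 4(b), it is enough to prove (3.3) for $i',i$ in the run of $v$. There, (3.2) equals $(m-z)(m^{\phi(m)+a_v-1}-1)$, where
$$\phi(m)=\frac{\log(b+A(y))}{b+y},\qquad b=\log z,\quad y=\log\frac mz,\quad A(y)=\frac y{1-e^{-y}}.$$
We claim that $\phi'(m)<0$, that is,
$$(b+A)\log(b+A)>(b+y)A'(y).$$
For $b=0$ this holds because $\log A(y)=-\log\int_0^1e^{-ty}\,dt$ is strictly concave and vanishes at $0$. The difference of the two sides increases with $b$, since $A\ge1$ and $A'<1$. This proves the claim.

By compactness $\phi(m_{i'})\le\phi(m_i)-c$, and (3.3) follows. ∎

*Derivation of (1.2).* In that example $\ell_2=\dots=\ell_5=3$, so the indices $1,\dots,4$ are not tight. As $T_6/T_5\to\infty$, the equation $D_6=0$ forces $a_6\to\alpha$, where $2^\alpha\log2=1$. If also $T_5\to\infty$ and $\mu_5\to0$, then
$$D_5/T_5\to7^{\alpha-1}(7\log7-2\log2)-5=-0.10\ldots,$$
which is impossible. Hence $\mu_5\gg1$, $\beta_5\asymp1/T_5$ and $\beta_6\asymp T_5/T_6$. Theorem 1 now gives (1.2).

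## 4. Flags

A *flag* $\pi$ consists of a partition $\pi_t$ of the available colours for each cell $t$, such that colours in the same part of $\pi_{t+1}$ lie in the same part of $\pi_t$. For $t$ in block $i$, let $H_t(\pi_t)$ be the entropy of $\pi_t$ under $(p_{ij})_j$. Put
$$F(\pi)=\sum_i\ \sum_{t\text{ in block }i}\big(\lambda_iH_t(\pi_t)-|\pi_t|+1\big).$$

The *standard partition* $[v]$ has the available colours $j\le v$ as singletons, and all other available colours in one part. The one-part partition $[0]$ is called *trivial*.

A *model flag* is specified by $r_0\in\{0,\dots,R\}$ and cells $s_r\in J_r$ for $r>r_0$. It equals $[v_{r_0}]$ on $[1,T_{v_{r_0}}]$. For $r>r_0$ and $t\in J_r$, it equals $[v_r]$ if $t>s_r$ and is trivial otherwise.

**Lemma 6.** *Every flag $\pi$ has $F(\pi)\ge0$, and differs from some model flag in $O(F(\pi))$ cells.*

*Proof.* For each $j\le k$ there is an integer $\tau_j\in[0,T_j]$ such that $j$ is the largest element of its part of $\pi_t$ exactly when $\tau_j<t\le T_j$. Within each run, rearrange the $\tau_j$ in increasing order to obtain $\tau'_j$. Then still $\tau'_j\le T_j$. Put
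$$A_t=\{j:\tau_j<t\le T_j\},\qquad A'_t=\{j:\tau'_j<t\le T_j\}.$$
Within each run these two sets have the same size, and $A'_t$ consists of the first available colours.

*Step 1: entropy inequalities.* Let $t$ lie in block $i$, and let $\Pi_j$ be the part of $\pi_t$ with largest element $j$. The chain rule gives
$$H_t(\pi_t)=\sum_{j\in A_t}\mathsf H\Big(p(\Pi_j),\ p\Big(\bigcup_{l>j}\Pi_l\Big)\Big).$$
Here $\Pi_j\supseteq\{j\}$ and $\bigcup_{l>j}\Pi_l\supseteq\{j+1,\dots,k+1\}$. If all these inclusions are equalities, then $\pi_t$ is standard. Hence
$$\lambda_iH_t(\pi_t)-|\pi_t|+1\ge\sum_{j\in A_t}g_j(i)+c\,\mathbf 1_{\pi_t\text{ not standard}}.\tag{4.1}$$
We also have
$$\lambda_iH_t(\pi_t)-|\pi_t|+1\ge\sum_{j\in A'_t}g_j(i).\tag{4.2}$$

To see this, consider a run ending at $v$ with $n$ available colours, each of probability $p$, of which $r$ lie in $A_t$. Combine its terms in the chain rule into a single $\mathsf H$, and delete the colours of earlier runs. This can only decrease the value, and leaves
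$$\mathsf H(n_1p,\dots,n_rp,(z_v+n_0)p),\qquad n_1,\dots,n_r\ge1,\quad n_0+\dots+n_r=n.$$
Since $z_v\ge1$, majorisation shows that this is at least $\mathsf H(p,\dots,p,(z_v+n-r)p)$. The latter is the sum of $\mathsf H(p_{ij},p_{i,>j})$ over the first $r$ available colours of the run. This proves (4.2).

*Step 2: a concavity argument.* Put $\psi_v(s)=\min\{s,\ T_v(T_{v+1}-s)/\ell_{v+1}\}$ and
$$\Psi=\sum_{v\text{ not tight}}\big(\min(\tau'_{v+1},T_v)-\tau'_v\big)+\sum_{v<k\text{ tight}}\psi_v(\tau'_{v+1}).$$
All terms are nonnegative. We claim that, for a small $\varepsilon=\varepsilon(k)>0$,
$$\sum_jG_j(\tau'_j)\ge\varepsilon\Psi.\tag{4.3}$$
We prove this on the whole polytope of real vectors $\tau'$ that are nondecreasing within runs and satisfy $0\le\tau'_j\le T_j$.

By Lemma 4(b), $G_j$ is concave, and for $j\ge2$ its slope drops by at least $c$ at $T_{j-1}$. The function $\Psi$ is a sum of functions of one variable. Its only kink in $\tau'_j$ is at $T_{j-1}$, and has bounded size by Lemma 4(c). So the difference of the two sides of (4.3) is concave for small $\varepsilon$, and it suffices to check the vertices.

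At a vertex, take a maximal string $\tau'_{j_0}=\dots=\tau'_v=s$ within a run. Either $s=T_{j_0}$, or $s=0$ and $j_0$ starts the run. In both cases the string contributes $F_v(s)$ to the left side of (4.3).

Its contribution to the first sum in $\Psi$ vanishes unless $v$ is not tight. In that case it is at most $T_v-s\ll F_v(s)$, by Lemma 5.

A term $\psi_{j-1}(s)$ of the second sum, with $j_0\le j\le v$, vanishes if $s=0$ or $j=j_0$. Otherwise it equals $s$, and $T_v-s\ge\ell_j\gg s$. So it is $O(F_v(s))$ by Lemma 5. This proves (4.3).

*Step 3: structure.* Call $t$ *exceptional* if either

* $\tau'_v<t\le\min(\tau'_{v+1},T_v)$ for some non-tight $v$, or
* $t\le\tau'_{v+1}\le T_v$ for some tight $v<k$.

By (4.2) and (4.3), there are at most $\Psi\ll F(\pi)$ such cells.

Let $t$ be non-exceptional, and suppose that $v<k$, $v\in A'_t$ and $v+1\notin A'_t$. Then $v$ is tight and $\tau'_{v+1}>T_v$. If the run of $v$ ends at $v^*>v$, then $v^*-v$ of its $\tau_j$ exceed $T_v$. These must be $\tau_{v+1},\dots,\tau_{v^*}$, so $A_t$ and $A'_t$ agree on this run. They agree trivially on runs where $A'_t$ contains all or none of the available colours. Thus $A_t=A'_t$, and the largest element of this set, if there is one, is tight.

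Now apply (4.1) at non-exceptional cells and (4.2) elsewhere. By (4.3), $\pi_t$ is standard outside $O(F(\pi))$ cells. Hence, outside $O(F(\pi))$ cells, $\pi_t=[v]$, where $v$ is the largest tight index with $\tau'_v<t\le T_v$, or $v=0$ if there is none.

Let $r_0$ be the largest $r$ with $\tau'_{v_r}\le T_{v_{r-1}}$, or $0$ if there is none. Put $s_r=\tau'_{v_r}$ for $r>r_0$. If $r_0>0$, telescoping gives $\tau'_{v_{r_0}}\le\Psi$. The resulting model flag therefore has the required property. ∎

## 5. Change of measure

Under $\mathbb P^*$, let the $X_t$ in block $i$ be independent Poisson variables of mean $\lambda_i$, and colour the points independently with law $(p_{ij})_j$. Sizes keep their laws. Put
$$\Lambda=\sum_iX(\text{block }i)\log\lambda_i-\sum_ja_jT_j.$$
On uncoloured configurations,
$$d\mathbb P=e^{\Phi-\Lambda}\,d\mathbb P^*.\tag{5.1}$$

For a flag $\pi$, let $[\chi]_\pi$ be the set of colourings that agree with $\chi$ modulo $\pi_t$ at every point of every cell $t$. Define
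$$S(\pi)=-\log\mathbb P^*([\chi]_\pi\mid X)-\sum_t(|\pi_t|-1),\qquad \xi(\pi)=S(\pi)-F(\pi).$$
Then $\xi(\pi)$ is a linear combination, with bounded coefficients, of the centred numbers of points of each colour in each cell.

For $0\le s\le T_v$, let $\pi^{v,s}$ be the flag that equals $[v]$ for $t>s$ and is trivial for $t\le s$. Write $S_v(s)=S(\pi^{v,s})$ and $\xi_v(s)=\xi(\pi^{v,s})$. For $v=v_r$, we have $F(\pi^{v,s})=F_v(s)$ when $s=0$ or $s\ge T_{v_{r-1}}$.

**Every colouring satisfies**
$$\sum_v\mu_vS_v(0)=\sum_v\mu_v\xi_v(0)=\Lambda.\tag{5.2}$$
Indeed, by partial summation a point of colour $j$ in block $i$ contributes
$$\sum_{i\le l<j}a_l\log(m_l/z_l)+a_j\log m_j=\log\lambda_i$$
to the first sum. The deterministic terms give $-\sum_j a_jT_j$, and $\mu_vD_v=0$. In particular $\mathbb E^*\Lambda=0$.

### Critical blocks

Fix $r$, and write $v=v_r$, $a=a_v$, $w=w_v$. The $r$th *critical block* is a longest block $i$ with $v_{r-1}<i\le v$. We take $i=i(v)$ if possible. Put
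$$\ell=\ell_i,\qquad x=T_v-T_i,\qquad y=T_{i-1}+D_v.$$
Lemma 4(c) gives $\ell\asymp T_v$. The function $F_v$ is linear on each block, and Lemma 5 gives
$$\begin{gathered}F_v(T_i)\asymp x,\qquad F_v(T_{i-1})\asymp y,\\ F_v(s)\gg T_v-s\ \ (s\ge T_i),\qquad F_v(s)\gg s\ \ (T_{v_{r-1}}\le s\le T_{i-1}).\end{gathered}\tag{5.3}$$

Split the block into a *bottom*, a *middle* and a *top*, the outer two having $n=\lfloor\ell/3\rfloor$ cells each. The *top walk* and the *bottom walk* are
$$\xi_v(T_i-t)-\xi_v(T_i)\quad\text{and}\quad\xi_v(T_{i-1}+t)-\xi_v(T_{i-1})\qquad(0\le t\le n).$$
A point of this block contributes
$$\iota=\log m_i-\mathbf 1_{\text{colour}>v}\log z_v\tag{5.4}$$
to $S_v$. For $r<R$ the two values of $\iota$ differ by $\asymp1$. For $r=R$ they coincide.

Let $\vartheta$ be the standard deviation of $\iota$ divided by its mean, let $\gamma=\gamma(a,\vartheta)$, and put
$$\rho(h,\delta)=\min\{1,h(\delta+n^{-1/2})\}^\gamma.$$
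Then
$$\rho(1+x,y/\ell)\ \rho(1+w+y,x/\ell)\asymp\beta_v^{\gamma_v}.\tag{5.5}$$
If $i=i(v)$, then $\gamma=\gamma_v$, and (5.5) follows by considering the cases $x\ge\sqrt\ell$, $y\ge\sqrt\ell$ and $x,y\le\sqrt\ell$. Otherwise $y\gg T_v$ and $T_v-T_{i(v)}\gg T_v$, so both sides are $\asymp1$.

Theorem 2 is thus equivalent to
$$\mathbb E^*[e^{-\Lambda}\mathcal M]\asymp\Theta^*:=T_k^{-1/2}\prod_{r<R}\Big(\frac{w_{v_r}}{\sqrt{T_{v_r}}}\Big)^{a_{v_r}}\prod_{r\le R}\beta_{v_r}^{\gamma_{v_r}}.\tag{5.6}$$

### Regularity

Let $\operatorname{dist}$ denote distance to $\{T_0,\dots,T_k\}$. A *piece* is a non-critical block, or one of the three parts of a critical block. A coloured piece $I$ is *$K$-regular* if, for each colour and each interval $J\subseteq I$, the number of points of that colour in $J$ differs from its mean by at most
$$K|J|^{1/2}(|J|+\operatorname{dist}J)^{1/10},\tag{5.7}$$
and by at most $K|I|^{1/2}$ when $J=I$. High moments and a union bound show that a piece is $K$-regular with probability at least $0.9$ once $K$ is a large constant.

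## 6. Persistence estimates

In this section all probabilities are taken under $\mathbb P^*$.

**Lemma 7.** *The estimate (1.1) holds uniformly for $\frac12\le a\le1$ and bounded $\vartheta\ge0$. Moreover, let $Y$ be a top or bottom walk, let $h\ge1$ and $\delta\ge0$, and write $\rho=\rho(h,\delta)$.*

(a) *We have $\mathbb E\big[\mathbb P(Y_t\ge-h-\delta t-t^{1/3}\text{ for all }t\le n\mid X)^a\big]\ll\rho$.*

(b) *For each constant $K_0$ there is $K$ such that the following holds for $n\ge K$. Let $\mathcal G$ be the event that the piece is $K$-regular, $Y_n\ge K_0\sqrt n$, and*
$$Y_t\ge t^{1/3}-h-\delta t-K\qquad(t\le n).$$
*Put $p=\mathbb P(\mathcal G\mid X)$. There is a set $\mathcal X$ of count vectors on the piece with $\mathbb E[p^a\mathbf 1_{\mathcal X}]\gg\rho$, on which $p\gg n^{-10}$ and*
$$\mathbb P(\mathcal G\mid X,\text{ colours in the first $m$ cells of the walk})\ll m^{10}p\qquad(1\le m\le n).$$

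*Proof.* We may assume $\delta\le1$. Put $\Delta_0=(0,1]$ and $\Delta_j=(2^{j-1},2^j]$, and extend $Y$ to an infinite random walk.

*Step 0: coupling.* Independently on each $\Delta_j$, apply the Skorokhod embedding separately to the centred counts and to the i.i.d. sequence of centred values $\iota$. This couples $Y$ with $Z=c_*(W+\vartheta B)$, where $c_*\asymp1$. The pair $(X,W)$ is independent of the pair formed by the colour sequences and $B$.

On $\Delta_j$, the embedding times and the partial sums of the counts deviate from their means by $O_A(2^{j/2})$ in every $L^A$ norm. Let $e_j$ be the largest discrepancy between increments of $Y$ and of $Z$ on $\Delta_j$, with $Y$ regarded as a step function. The Brownian modulus of continuity gives
$$(\mathbb Ee_j^A)^{1/A}\ll_A2^{0.3j}.$$

Write $\|E\|=\mathbb E[\mathbb P(E\mid X,W)^a]$. This set function is monotone and subadditive, and $\mathbb P(E)\le\|E\|\le\mathbb P(E)^a$. It is multiplicative for events depending on disjoint families of the $\Delta_j$, or on increments of $Z$ over disjoint intervals. For increasing events of $Z$, the Harris–FKG inequality, applied first to $B$ and then to $W$, gives $\|E\cap E'\|\ge\|E\|\,\|E'\|$.

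*Step 1: the power law.* Let $\mathcal S(h,n)$ be the event that $Z\ge-h$ on $[0,n]$, and put $f(r)=\|\mathcal S(1,r^2)\|$. By scaling, $\|\mathcal S(h,n)\|=f(\sqrt n/h)$. The reflection principle gives $r^{-1}\ll f(r)\ll r^{-a}$ for $r\ge1$.

Requiring $Z_{r^2}\ge r$ and using FKG gives $f(rs)\gg f(r)f(s)$ for $r,s\ge1$. Consequently $f(r/u)\ll uf(r)$ for all $r>0$ and $u\ge1$.

If $Z_n>u\sqrt n$ with $u\ge1$, then for some $j\ge0$ the increment of $Z$ on $(4^{-j-1}n,4^{-j}n]$ exceeds $u\sqrt n\,2^{-j/2}/4$. Keeping only survival up to time $4^{-j-1}n$, we get
$$\|\mathcal S(h,n)\cap\{Z_n>u\sqrt n\}\|\ll\sum_j2^je^{-cu^22^j}f(\sqrt n/h)\ll e^{-cu^2}f(\sqrt n/h).\tag{6.1}$$
Splitting according to $Z_{r^2}/r$ now gives
$$f(rs)\ll f(2rs)\ll\sum_{u\ge1}e^{-cu^2}f(r)f(s/u)\ll f(r)f(s).$$
Fekete's lemma, applied in both directions, yields $f(r)\asymp r^{-\gamma}$ with $a\le\gamma\le1$. The constant $c_*$ does not affect $\gamma$, and $\gamma=1$ when $\vartheta=0$. This proves (1.1).

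*Step 2: removing unlikely events.* If $E$ depends only on one interval $\Delta_j=(m,m']$, then
$$\|\mathcal S(h,n)\cap E\|\ll\mathbb P(E)^{a/2}\,\|\mathcal S(h,n)\|.\tag{6.2}$$
For $n\le2m'$, keep only survival up to time $\min(m,n)$. Otherwise put $h'=h+\sqrt{m'}$, and split according to the positive parts of $Z_m/h'$ and $(Z_{m'}-Z_m)/h'$. By (6.1), the left side is
$$\ll\sum_{u,u'\ge1}e^{-cu^2}(h/h')^\gamma\cdot\big(\mathbb P(E)e^{-cu'^2}\big)^{a/2}\cdot(u+u')\min(1,h'/\sqrt n)^\gamma.$$
This gives (6.2).

*Step 3: moving the barrier.* Let $g$ be continuous and linear on each $\Delta_j$, with $g(0)=0$. Write its increment on $\Delta_j$ as $c_*\epsilon_j|\Delta_j|^{1/2}$, and suppose that $\sum|\epsilon_j|\ll1$.

Let $\zeta_j$ be the normalised increment of $W$ on $\Delta_j$. Let $\mathbb Q$ be the probability measure with density proportional to $\mathbb P(\mathcal S(h,n)\mid W)^a$. The Cameron–Martin formula for $W$ gives
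$$\|Z+g\ge-h\text{ on }[0,n]\|=\|\mathcal S(h,n)\|\ \mathbb E_{\mathbb Q}\exp\Big(\sum\epsilon_j\zeta_j-\tfrac12\sum\epsilon_j^2\Big).$$
By (6.2), the $\zeta_j$ have uniformly Gaussian tails under $\mathbb Q$. Convexity of the exponential then bounds the last expectation above and below by positive constants.

Put $n_0=\min(n,\delta^{-2})$, so that $\|\mathcal S(h,n_0)\|\asymp\rho$. Apply the preceding estimate on $[0,n_0]$ to the dyadic interpolations of $Ct^{1/3}+\delta\min(t,2n_0)$ and of $-2t^{2/5}$. We obtain
$$\|Z_t\ge-h-\delta t-Ct^{1/3}\text{ on }[0,n]\|\ll\rho,\tag{6.3}$$
$$\|Z_t\ge t^{2/5}-h-1\text{ on }[0,n_0]\|\gg\rho.\tag{6.4}$$

*Step 4: proof of (a).* Among the $j$ for which $\Delta_j$ meets $(0,n]$, call $j$ bad if $e_j>2^{j/3}$. If none is bad, then $|Y_t-Z_t|\ll1+t^{1/3}$ and (6.3) applies.

Otherwise let $j$ be the last bad index, and put $m=2^j$. For $u\ge1$, the event that $j$ is bad and $(u-1)m\le|Y_m|<um$ has probability $\ll(mu)^{-10}$. After time $m$, the increments of $Z$ satisfy the event in (6.3) with $Cumh$ in place of $h$. This costs $O(um\rho)$ in $\|\cdot\|$. When $m>n/2$ that bound is trivial, since $\rho\ge n^{-1/2}$. Summing over $j$ and $u$ proves (a).

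*Step 5: proof of (b).* Intersect the event in (6.4) with $\{Z_n\ge(K_0+1)\sqrt n\}$. If $n_0<n$, intersect also with $\{Z_t\ge-\delta t/2\text{ for }t\ge n_0\}$. Both events are increasing and have probability $\gg1$. So the intersection has $\|\cdot\|\gg\rho$. On it, $Z_t\ge t^{2/5}-h-\delta t-C$ throughout $[0,n]$.

For each $\Delta_j$ meeting $(0,n]$, remove the event that one of the following happens:

* $e_j>K'2^{j/3}$;
* a colour count on some interval $J\subseteq\Delta_j$ deviates from its mean by more than $K'|J|^{1/2}2^{j/10}$;
* a colour count on $\Delta_j\cap(0,n]$ deviates from its mean by more than $K'(2^jn)^{1/4}$.

This event has probability $\ll K'^{-2}(2^{-j}+(2^j/n)^{1/2})$. By (6.2), for a large constant $K'$ the removals lose at most half of the value of $\|\cdot\|$. What remains lies in $\mathcal G$ if $K$ is large. Thus $\mathbb Ep^a\gg\rho$.

On $\mathcal G$ we have $Y_m\le Cm$. So the conditional probability in (b) is at most
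$$\varpi_m=\mathbb P\big(Y_t-Y_m\ge-h-Cm-\delta(t-m)\text{ for }m\le t\le n\mid X\big).$$
By (a), whose proof applies to walks of any length, $\mathbb E\varpi_m^a\ll m\rho$. Let $\mathcal X$ be the set where $\varpi_m\le K''m^{10}p$ for all $m\le n$. Its complement contributes
$$\ll\sum_m(K''m^{10})^{-a}m\rho$$
to $\mathbb Ep^a$, which is less than half of it for large $K''$. Finally, $\varpi_n=1$ gives $p\gg n^{-10}$ on $\mathcal X$. ∎

## 7. The upper bound

### Step 1: sparse configurations

Call $X$ *sparse* if $X(J)\le C|J|$ for every initial or final segment $J$ of a block. For large $C$, under the original measure,
$$\mathbb EL\ll\mathbb E[L\mathbf 1_{\rm sparse}].$$
To prove this, impose the conditions for the $2k$ nested families of segments one family at a time. If $J$ is the longest violating segment of the current family, then emptying $J$ restores that family's conditions and preserves the earlier ones. By (2.1), such configurations contribute at most
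$$e^{|J|}\,\mathbb E\big[(k+1)^{X(J)}\mathbf 1_{X(J)>C|J|}\big]\le e^{-|J|}$$
times the expectation with the conditions imposed. Now sum over $J$.

Assume from now on that $X$ is sparse. The points in cells $t\le s$ have total size $\ll e^s(1+\operatorname{dist}s)$. Hence $\mathcal M\ll1$.

Within a class $[\chi]_{\pi^{v,s}}$, the coordinates $j\le v$ of $\Sigma$ vary only through cells $t\le\min(s,T_j)$. So the class contributes to $\mathcal M$ at most
$$C(1+\operatorname{dist}s)^ke^{-\sum_{j\le v}(T_j-s)_+}
=C(1+\operatorname{dist}s)^k\,e^{S_v(s)}\,\mathbb P^*([\chi]_{\pi^{v,s}}\mid X).\tag{7.1}$$

### Step 2: one critical block

Let $r<R$, and use the notation of Section 5. For $U\ge1$ and $\kappa\in\mathbb R$, let $E_r(U,\kappa)$ be the event that
$$\begin{aligned}S_v(T_i-t)&\ge-U-t^{1/3}&&(0\le t\le n),\\ S_v(s)&\ge\kappa-U-s^{1/3}&&(0\le s\le T_v),\\ \mu_v(S_v(0)-\kappa)&\le U.\end{aligned}$$
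We construct $p_r\ge e^{-T_v}$, depending only on the counts in the critical block, such that
$$\mathbb E^*p_r^a\ll(w/\sqrt{T_v})^a\beta_v^{\gamma_v},\tag{7.2}$$
and such that, for sparse $X$ and all $U,\kappa$,
$$\mathbb P^*(E_r(U,\kappa)\mid X,\text{ colours outside the block})\ll U^Cp_r.\tag{7.3}$$

By sparseness $S_v(T_i)\le Cx$. So, by (5.3), on $E_r(U,\kappa)$ the top walk stays above
$$-u(1+x+ty/\ell)-t^{1/3}\tag{7.4}$$
for some integer $u\ll U$. Let $P_u$ be the conditional probability of this given $X$, and put $\bar P=\sum_{u\ge1}u^{-10}P_u$. Lemma 7(a) gives $\mathbb E^*\bar P^a\ll\rho(1+x,y/\ell)$.

If $\mu_v\sqrt{T_v}\le1$, then $w\asymp\sqrt{T_v}$ and the second factor in (5.5) is $\asymp1$. In this case take $p_r=\bar P+e^{-T_v}$.

Otherwise $w\asymp1/\mu_v$, and $S_v(T_{i-1})\le\kappa+CU(w+y)$. So the bottom walk stays above
$$-u(1+w+y+tx/\ell)-t^{1/3}\tag{7.5}$$
for some $u\ll U$. Define $\bar P'$ from (7.5) in the same way as $\bar P$.

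Also $S_v(0)$ lies in a fixed interval of length $O(Uw)$. Given $X$ and all colours outside the middle, (5.4) and the usual bound for binomial probabilities show that this has probability $\ll Uw(1+X(\text{middle}))^{-1/2}$. So take
$$p_r=\bar P\bar P'\,w\,(1+X(\text{middle}))^{-1/2}+e^{-T_v}.$$
Then (7.3) holds, and (7.2) follows from independence and (5.5).

### Step 3: covering all colourings

Put $\sigma_r=-\log p_r$ for $r<R$, and $\sigma_R=0$. Define $\omega$ and $\kappa_r$ by
$$\Lambda=\sum_ra_{v_r}\sigma_r-a_1\omega,\qquad\kappa_r=\sigma_1+\dots+\sigma_r-\omega.$$
By (5.2), every colouring satisfies
$$\sum_r\mu_{v_r}(S_{v_r}(0)-\kappa_r)=0.\tag{7.6}$$
We claim that
$$\mathcal M\ll(1+\omega)^Ce^{-\omega}\qquad\text{if }\omega\ge0.\tag{7.7}$$

First consider colourings with $S_{v_r}(s)<-\omega-(\operatorname{dist}s)^{1/3}$ for some $r,s$. Summing (7.1) over classes, and then over $r$ and $s$, shows that they contribute $O(e^{-\omega})$.

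For any other colouring $\chi$, choose $(r,s)$ to minimise $S_{v_r}(s)+s^{1/3}-\kappa_r$, and call the minimum $-g$. By (7.6) we have $g\ge0$, and $\mu_{v_{r'}}(S_{v_{r'}}(0)-\kappa_{r'})\le g$ for every $r'$.

Changing $\chi$ within $[\chi]_{\pi^{v_r,s}}$ changes each function $S_{v_{r'}}$ with $r'\le r$ by $O(s)$. So the whole class lies in $E_{r'}(U,\kappa_{r'})$ for all $r'\le\min(r,R-1)$, where $U=C(1+s+\lfloor g\rfloor+\omega)$.

The event $E_{r'}$ involves only cells up to $T_{v_{r'}}$. We may therefore apply (7.3) successively in decreasing order of $r'$. For fixed $r$, $s$ and $\lfloor g\rfloor$, the classes in question have total conditional probability $\ll U^Ce^{-\sigma_1-\dots-\sigma_r}$. By (7.1) they contribute
$$\ll U^Ce^{-\omega-\lfloor g\rfloor-s^{1/3}}.$$
Summing proves (7.7).

### Step 4: the last critical block

Now take $r=R$. On this block, $S_k(s)$ depends only on $X$. Let $u\ge1$ be the least integer such that $S_k(s)\ge-u-(\operatorname{dist}s)^{1/3}$ for $T_{i-1}\le s\le T_i$. Then (7.1) gives $\mathcal M\ll e^{-u}$. Combining this with (7.7) and $\frac12\le a_1\le1-c$, we get
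$$e^{-\Lambda}\mathcal M\ll e^{-c(|\omega|+u)}\prod_{r<R}p_r^{a_{v_r}}.\tag{7.8}$$

Condition on the counts outside this block. They determine all the $p_r$. Suppose that $X$ is sparse and $|\omega|+u\le U$.

Since $\sigma_r\le T_{v_r}\le T_{i-1}=y$ for $r<R$, we have $\Lambda\le C(U+y)$. Sparseness gives $a_kS_k(T_{i-1})=\Lambda+O(y)$ and $S_k(T_i)\le Cx$. So the top and bottom walks stay above (7.4) and (7.5), with $CU$ in place of $u$.

Given the counts in the top and bottom, the condition $|\omega|\le U$ confines $X(\text{middle})$ to $O(U)$ values. By Lemma 7(a), in which the conditional probabilities are now indicators, these events together have probability $\ll U^C\beta_kT_k^{-1/2}$.

Sum (7.8) over $U$ and apply (7.2). This gives $\mathbb E^*[e^{-\Lambda}\mathcal M\mathbf 1_{\rm sparse}]\ll\Theta^*$. By Step 1 and (5.1), the upper bound in (5.6) follows.

## 8. The lower bound

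By Lemma 6 there is $\eta=\eta(k)>0$ with the following property. Every flag $\pi$ has a model flag $\pi^\circ$, differing from it in $d$ cells, such that
$$F(\pi)\ge\eta\,(d+F(\pi^\circ)).\tag{8.1}$$
Here we used $F(\pi^\circ)\le F(\pi)+Cd$. We may assume that $T_k$ is large, since otherwise $\mathbb E\mathcal M\asymp1\asymp\Theta$.

**Proposition 8.** *There is a set $\mathcal X$ of count vectors with $\mathbb E^*[e^{-\Lambda}\mathbf 1_{\mathcal X}]\gg\Theta^*$. For each $X\in\mathcal X$ there are numbers $\sigma_r\ge0$ and a probability measure $\nu$ on colourings, depending only on $X$, such that every $\chi$ in the support of $\nu$ satisfies the following.*

(i) *Every piece is $O(1)$-regular, and $\xi_{v_r}(0)\ge\sigma_1+\dots+\sigma_r-C$ for all $r$.*

(ii) *For $s\in J_r$, the quantity $\xi_{v_r}(s)+\eta F_{v_r}(s)$ is at least one of*
$$c(T_{v_r}-s)^{1/3}-C,\qquad\sigma_r+cs^{1/3}-C.$$

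(iii) *If a flag $\pi$ is nontrivial in $n_r$ cells of the $r$th critical block, then*
$$\nu([\chi]_\pi)\ll\mathbb P^*([\chi]_\pi\mid X)\prod_r\min\{e^{\sigma_r},(1+n_r)^C\}.$$

*Proof.* We choose a small constant $\varepsilon$, then a large $K_0$, then the regularity constants, and finally a large $L_0$.

If $T_{v_r}<L_0$, treat the three parts of the $r$th critical block like non-critical blocks, and put $\sigma_r=0$. For such $r$, regularity makes all the quantities in (i) and (ii) bounded, and the corresponding factors of $\Theta^*$ are $\asymp1$. Below, "critical" refers to the remaining $r$.

*Non-critical pieces.* Require of the counts that $K$-regularity has conditional probability at least $\frac12$. This holds with probability at least $\frac12$. Sample the colours conditioned on regularity.

*Tops and bottoms.* Apply Lemma 7(b) with
$$(h,\delta)=(1+\varepsilon x,\ \varepsilon y/\ell)\ \text{ for the top},\qquad(h,\delta)=(1+w+\varepsilon y,\ \varepsilon x/\ell)\ \text{ for the bottom}.$$
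Require the counts to lie in the sets it provides, and sample the colours conditioned on the events $\mathcal G$. If $p,p'$ are their conditional probabilities, put
$$e^{-\sigma_r}=pp'\,w/\sqrt{T_v}\quad(r<R),\qquad e^{-\sigma_R}=pp'.$$
Then $0\le\sigma_r\ll\log\ell$. All the samples so far are independent.

*Middles, $r<R$.* Require the centred partial sums of the counts to be $O(\sqrt\ell)$. Require also that (5.7), with $K=1$, fails on the middle with conditional probability at most $1/\ell$. Together these hold with probability at least $\frac12$, by Kolmogorov's inequality and high moments, since $\operatorname{dist}\asymp\ell$ here.

Colour the middles in increasing order of $r$. Condition each on being $O(1)$-regular and on the two events
$$w\le\xi_v(0)-(\sigma_1+\dots+\sigma_r)\le Cw,\tag{8.2}$$
$$\xi_v\ge\min\{\text{its values at the two ends of the middle}\}-(K_0-1)\sqrt n\quad\text{on the middle}.\tag{8.3}$$
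We check that this conditioning event has probability $\gg w/\sqrt\ell$, whatever was sampled before.

By regularity, the other pieces contribute $O(\sqrt\ell)$ to $\xi_v(0)$. So, by (5.4), condition (8.2) holds for $\gg w$ values of the number of middle points with colour at most $v$. This number is binomial, and these values are within $O(\sqrt\ell)$ of its mean. Thus (8.2) has probability $\gg w/\sqrt\ell$.

Given this number, those points form a uniformly random subset. By the maximal inequality for sampling without replacement, their partial counts stay within $C\sqrt\ell$ of the linear interpolation with probability at least $\frac34$. This constant $C$ depends only on $k$. So (8.3) holds with probability at least $\frac34$, for a $K_0$ that does not depend on the regularity constants.

By Chebyshev's inequality, all colour totals are within $O(\sqrt\ell)$ of their means with conditional probability at least $\frac34$. Finally, failure of (5.7) costs at most $1/\ell$, which is negligible for large $L_0$. The regularity constant may grow with $r$, but there are at most $k$ steps.

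*The last middle.* Given all other counts, prescribe its total count so that
$$\Lambda=\sum_ra_{v_r}\sigma_r+O(1).\tag{8.4}$$
We have $\mathbb E^*\Lambda=0$, and all other pieces admit regular colourings. So the prescribed total is within $O(\sqrt\ell)$ of its mean, and has probability $\gg T_k^{-1/2}$.

Given the total, the points fall independently and uniformly in the cells. Hence (8.3), which now depends only on the counts, holds with probability at least $\frac34$. Require it, together with the same condition on (5.7) as before. The latter fails with unconditional probability $O(\ell^{-2})$. Sample the colours conditioned on $O(1)$-regularity, which has conditional probability at least $\frac12$.

This defines $\mathcal X$ and $\nu$. By (8.4), independence, Lemma 7(b) and (5.5), we have $\mathbb E^*[e^{-\Lambda}\mathbf 1_{\mathcal X}]\gg\Theta^*$.

*Proof of (i).* For $r<R$ use (8.2). Since $\mu_vw_v\le1$, equations (5.2), (8.2) and (8.4) give $\xi_k(0)=\sum_r\sigma_r+O(1)$. As $w_k\asymp1$, we also have $\xi_v(0)\ge\sigma_r+w-C$ for every $r$.

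*Proof of (ii).* Regularity, the events $\mathcal G$, (8.3) and (5.3) give the following bounds.

| Position of $s\in J_r$ | $\xi_v(s)+C$ is at least | $F_v(s)\gg$ |
|---|---|---|
| above the critical block | $-C(T_v-s)^{3/5}$ | $T_v-s$ |
| top, $s=T_i-t$ | $t^{1/3}-Cx^{3/5}-\varepsilon(x+ty/\ell)$ | $x+ty/\ell$ |
| middle | $\sqrt n-C(x+y)^{3/5}$ | $x+y$ |
| bottom, $s=T_{i-1}+t$ | $\sigma_r+t^{1/3}-Cy^{3/5}-\varepsilon(y+tx/\ell)$ | $y+tx/\ell$ |
| below the critical block | $\sigma_r-Cs^{3/5}$ | $s$ |

Take $\varepsilon$ small in terms of $\eta$. The first three rows give the first alternative in (ii), and the last two give the second.

*Proof of (iii).* Membership of $[\chi]_\pi$ depends only on the cells where $\pi$ is nontrivial. In each block these form a final segment.

Treat the middles in decreasing order of $r$. If the segment misses the middle, its conditional law integrates to $1$. Otherwise bound its density by its supremum. The remaining pieces are independent.

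In every case the $r$th critical block costs a factor $O(e^{\sigma_r})$. If $n_r\le n$, Lemma 7(b) also bounds the cost by $O((1+n_r)^{10})$. If $n_r>n$, then $e^{\sigma_r}\ll n_r^C$. Each non-critical piece costs at most $2$. ∎

### Completion of the proof

It remains to show that $\mathbb E[\mathcal M\mid X]\gg1$ for $X\in\mathcal X$, where the expectation is over the sizes.

Apply Cauchy–Schwarz to $\sum_\chi\nu(\chi)\mathbf 1_{\Sigma(\chi)+[0,1)^k}$, and then Jensen's inequality. This gives
$$\frac1{\mathbb E[L\mid X]}\le\sum_{\chi,\chi'}\nu(\chi)\nu(\chi')\,\mathbb P\big(|\Sigma(\chi)-\Sigma(\chi')|_\infty\le1\mid X\big).$$

Given $\chi$ and $\chi'$, regard each point as an edge joining its two colours. Let $\pi_t$ be the partition of the available colours into the components formed by the edges from cells $\ge t$. Then $\pi$ is a flag and $\chi'\in[\chi]_\pi$.

Choose a spanning forest greedily, from the highest cell downwards. The cells of its edges are exactly the nonzero numbers $\tau_j$ of Section 4. The vectors $\mathbf e_j-\mathbf e_{j'}$ of its edges, with $\mathbf e_{k+1}=0$, are linearly independent. So, given all other sizes, the event $|\Sigma(\chi)-\Sigma(\chi')|_\infty\le1$ confines the size of each forest point to an interval of length $O(1)$. Its probability is therefore
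$$\ll e^{-\sum_j\tau_j}=e^{-\sum_jT_j}\exp\sum_t(|\pi_t|-1).$$

By (iii), it now suffices to prove that, for each $\chi$ in the support of $\nu$,
$$\sum_\pi e^{-S(\pi)}\prod_r\min\{e^{\sigma_r},(1+n_r)^C\}\ll1.\tag{8.5}$$

Group the flags according to $d$ and to the model flag $\pi^\circ$ in (8.1), with parameters $r_0$ and $(s_r)_{r>r_0}$. Cut $[1,T_k]$ at the $T_j$ and the $s_r$. On each resulting interval $\pi^\circ$ is constant and $\pi$ is monotone, so the cells where they agree form an interval. Hence every disagreement, and every change of $\pi$, lies within $d+1$ of a cut.

It follows that each group contains $O((1+d)^C)$ flags. Also, the disagreements form $O(1)$ intervals, each inside one piece, on which both flags are constant. Regularity gives
$$|\xi(\pi)-\xi(\pi^\circ)|\le Cd^{1/2}\Big(d+\sum_{r>r_0}\operatorname{dist}s_r\Big)^{1/10}\le\frac{\eta d}2+C+C\sum_{r>r_0}(\operatorname{dist}s_r)^{1/5}.$$

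We have $F(\pi^\circ)\ge\sum_{r>r_0}F_{v_r}(s_r)$ and $\xi(\pi^\circ)=\xi_{v_{r_0}}(0)+\sum_{r>r_0}\xi_{v_r}(s_r)$, with $\xi_0=0$. So (8.1) and (i) give
$$S(\pi)\ge\frac{\eta d}2+\sum_{r\le r_0}\sigma_r+\sum_{r>r_0}\Big(\xi_{v_r}(s_r)+\eta F_{v_r}(s_r)-C(\operatorname{dist}s_r)^{1/5}\Big)-C.$$

In (8.5), use the factor $e^{\sigma_r}$ if $r\le r_0$ or if the second alternative of (ii) holds at $s_r$. Otherwise use $(1+n_r)^C$, noting that $n_r\le T_{v_r}-s_r+d$. Since $\operatorname{dist}s_r\le\min(s_r,T_{v_r}-s_r)$, each group contributes
$$\ll(1+d)^Ce^{-\eta d/2}\prod_{r>r_0}\exp\big(-c\min(s_r,T_{v_r}-s_r)^{1/3}\big).$$
The sum over $d$, $r_0$ and the $s_r$ is bounded. This proves (8.5), and hence the lower bound in (5.6). Theorems 2 and 1 follow. ∎
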